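# Sharp Kahane–Khintchine and entropy inequalities for polynomials in log-concave, Gaussian and Rademacher variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal exponential constant in the comparison of moments of polynomials. For a polynomial $P$ of degree $d$ with values in any normed space, we prove
$$\|P\|_q\le (2q/p-1)^{d/2}\|P\|_p$$
on the discrete cube for $1\le p\le q$, and in Gauss space for $0<p\le q$. For arbitrary log-concave measures the same inequality holds with exponent $d$. In all three settings the base is optimal for every pair $p<q$ in the stated range. In particular, the best base in the $L^2$–$L^1$ inequality on the cube is $\sqrt3$, and the factor $d$ in the Gaussian Carbery–Wright inequality improves to $\sqrt d$. We also obtain sharp entropy bounds and the optimal exponential rate for the probability that a polynomial exceeds its mean.

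**Contents.** 1. Introduction. 2. Moment inequality derived from the decay of entropy. 3. The discrete cube. 4. Some applications of Theorem 1.1. Appendix.

## 1. Introduction

A basic consequence of Borell's dilation inequality [Bor74] is that the moments of a norm under a log-concave measure are comparable, with constants independent of the dimension. Tsuji [Ts] identified an entropy inequality behind this comparison. Write
$$\mathrm{Ent}_\mu(f)=\int f\log f\,d\mu-\int f\,d\mu\,\log\int f\,d\mu .$$
He showed that the dilation inequality for symmetric convex sets, with constant $\kappa$, gives
$$\mathrm{Ent}_\mu(f)\le\frac2\kappa\int\langle x,\nabla f\rangle\,d\mu \tag{1.1}$$
for smooth, integrable, symmetric quasi-convex $f\ge0$. One can take $\kappa=1$ for every log-concave probability measure, and $\kappa=2$ for the standard Gaussian measure $\gamma_n$. For powers of a norm, the resulting differential inequality bounds the ratio of the $L^q$ and $L^p$ norms by $(q/p)^{2/\kappa}$.

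Polynomials are the other principal application of dilation inequalities. Their sublevel sets need not be convex or symmetric, so (1.1) does not apply. Let $(E,|\cdot|_E)$ be a normed space and let $P\colon\mathbb R^n\to E$ be a polynomial of degree at most $d$, where $d\ge1$. We write
$$\|P\|_p=\Big(\int|P|_E^p\,d\mu\Big)^{1/p}.$$
After work of Bourgain [Bou] and Bobkov [Bob], Carbery and Wright [CW] proved that every log-concave probability measure satisfies
$$\|P\|_q\le\left(C\,\frac{\max\{qd,1\}}{\max\{pd,1\}}\right)^{d}\|P\|_p,\qquad 0<p\le q<\infty, \tag{1.2}$$
with an absolute constant $C$. Nazarov, Sodin and Volberg [NSV] derived estimates of this kind from their dilation inequality for Borel sets. Carbery and Wright also proposed that, for the Gaussian measure, the ratio in (1.2) can be replaced by its square root.

There is a parallel theory for the uniform measure on $\{-1,1\}^n$. Bonami [Bon] proved $\|P\|_q\le(q-1)^{d/2}\|P\|_2$ for real $P$ and $q\ge2$, and Borell [Bor79] treated vector-valued polynomials. Away from $p=2$, hypercontractivity is less precise for polynomials which are not homogeneous. The best known instance is the problem of finding the least $C_*$ such that
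$$\|P\|_2\le C_*^{\,d}\,\|P\|_1$$
for all $n$, all $d$ and all real $P$. The textbook bound is $C_*\le e$ [OD, Theorem 9.22]. Eskenazis and Ivanisvili [EI1] lowered it to $2.691$ by complex hypercontractivity. To our knowledge, the best previous bounds are $\sqrt3\le C_*\le2.41$, due to Ivanisvili and Xie [IX].

Our goal is to find the optimal base in all three settings. The answer is a single formula, in which the two values of $\kappa$ from (1.1) reappear.

**Theorem 1.1.** *Let $P\colon\mathbb R^n\to E$ be a polynomial of degree at most $d$, and let $0<p\le q<\infty$. Then*
$$\|P\|_q\le\left(\frac{2q}{p}-1\right)^{d/\kappa}\|P\|_p \tag{1.3}$$
*holds in each of the following cases.*

1. *$\mu$ is a log-concave probability measure on $\mathbb R^n$, and $\kappa=1$.*
2. *$\mu=\gamma_n$, and $\kappa=2$.*
3. *$\mu$ is the uniform measure on $\{-1,1\}^n$, $p\ge1$, and $\kappa=2$.*

**Theorem 1.2.** *Fix one of the three cases and admissible exponents $p<q$. Let $K_d$ be the supremum of $\|P\|_q/\|P\|_p$ over all $n$, all measures in that case, and all real polynomials of degree at most $d$ with $\|P\|_p>0$. Then*
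$$\lim_{d\to\infty}K_d^{1/d}=\left(\frac{2q}p-1\right)^{1/\kappa}.$$
*In particular, $C_*=\sqrt3$.*

When $P$ is real and $p$ is an even integer, cases (2) and (3) follow by applying hypercontractivity to $P^{p/2}$. That argument covers neither other exponents nor general normed spaces. Some restriction on $p$ is needed in case (3). Indeed, the indicator of a subcube of codimension $d$ has moment ratio $2^{d(1/p-1/q)}$, which violates (1.3) if $p<\log2$ and $q$ is close to $p$. We also stress that Theorem 1.2 concerns the base of the exponential. We do not compute $K_d$ for a fixed $d$.

The first application is the analogue of (1.1) for polynomials.

**Corollary 1.3.** *In each case of Theorem 1.1,*
$$\mathrm{Ent}_\mu(|P|_E^p)\le\frac{2pd}{\kappa}\int|P|_E^p\,d\mu . \tag{1.4}$$
*The factor $2/\kappa$ cannot be replaced by a smaller constant on any nondegenerate interval of admissible exponents $p$.*

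If $P$ is homogeneous of degree $d$, the right-hand side is exactly that of (1.1) for $f=|P|_E^p$, although no quasi-convexity is assumed. On the cube, (1.4) says that every probability density of degree $d$ has relative entropy at most $d$.

The second application confirms the square root improvement in Gauss space.

**Corollary 1.4.** *There is an absolute constant $C$ such that, for $\mu=\gamma_n$ and $0<p\le q<\infty$,*
$$\|P\|_q\le\left(C\,\frac{\max\{qd,1\}}{\max\{pd,1\}}\right)^{d/2}\|P\|_p . \tag{1.5}$$
*If $P$ is real and nonzero, then*
$$\gamma_n\big(|P|\le\varepsilon\|P\|_2\big)\le C\sqrt d\;\varepsilon^{1/d},\qquad\varepsilon>0 . \tag{1.6}$$
*The order $\sqrt d$ is optimal.*

The last application concerns the size of a set on which a polynomial can concentrate.

**Corollary 1.5.** *In each case of Theorem 1.1, put $D=2pd/\kappa$ and suppose that $D\ge1$. Then every Borel set $A$ with $\mu(A)\le\exp(-D-2D^{1/3})$ satisfies*
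$$\int_A|P|_E^p\,d\mu\le\frac25\int|P|_E^p\,d\mu . \tag{1.7}$$
*If $P$ is real and not $\mu$-a.e. constant, then*
$$\mu\Big(P>\int P\,d\mu\Big)>\exp\Big(-\frac{2d}\kappa-2\Big(\frac{2d}\kappa\Big)^{1/3}\Big), \tag{1.8}$$
*and the coefficient $2/\kappa$ of $d$ is optimal.*

On the cube, (1.8) replaces the classical bound $e^{-2d}/4$ [OD, Theorem 9.24] by the sharp rate $e^{-d-o(d)}$.

The proofs share one idea. We join a measure $\nu$ of relative entropy $H$ to $\mu$ by a path, in such a way that the entropy at time $t$ is at most $t^2H$ and the degree of $P$ is controlled along the path. This reduces (1.3) to a problem in one variable with weight $e^{-t^2}$, which is solved by the potential of the semicircle law.

The ingredients have classical sources. The one-variable problem belongs to the theory of weighted polynomials of Mhaskar–Saff and Rakhmanov; see [ST], and [Rak] for discrete nodes. Transport was applied to polynomials in [Bou]. The Maurey–Pisier rotation was applied to Gaussian polynomials in [EI2], and Hermite polynomials were used to test moment inequalities in [LC]. On the cube, where no continuous path is available, we combine the method of types [CT] with a blockwise form of Minsky–Papert symmetrization [MP].

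Section 2 treats the one-variable problem and proves cases (1) and (2) of Theorem 1.1. Section 3 proves case (3), and Section 4 proves the corollaries. Theorem 1.2 is proved in the Appendix.

## 2. Moment inequality derived from the decay of entropy

For probability measures $\nu\ll\mu$, set $H(\nu|\mu)=\mathrm{Ent}_\mu(d\nu/d\mu)$. When this is finite, Jensen's inequality gives
$$\int\log|P|_E\,d\nu\le\log\|P\|_p+\frac1pH(\nu|\mu). \tag{2.1}$$

In proving Theorem 1.1 we may assume that $p<q$ and $\|P\|_p=1$. Throughout the paper we use the notation
$$s=1-\frac pq\in(0,1),\qquad \tau=\operatorname{artanh}s=\frac12\log\Big(\frac{2q}p-1\Big).$$
It is enough to prove
$$\int\log|P|_E\,d\nu\le\frac1qH(\nu|\mu)+\frac{2d}\kappa\,\tau \tag{2.2}$$
for every compactly supported probability measure $\nu$ with bounded density with respect to $\mu$. To see this, take $d\nu$ proportional to $|P|_E^q\mathbf 1_{\{|x|\le r\}}\,d\mu$. Then
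$$\int\log|P|_E\,d\nu-\frac1qH(\nu|\mu)=\frac1q\log\int_{\{|x|\le r\}}|P|_E^q\,d\mu,$$
and (1.3) follows on letting $r\to\infty$.

### 2.1. The semicircle potential

Given $D,Q>0$, put $a=\sqrt{D/Q}$ and define
$$d\sigma(y)=\frac{2Q}\pi\sqrt{a^2-y^2}\,\mathbf 1_{[-a,a]}(y)\,dy,\qquad V(z)=\int\log|z-y|\,d\sigma(y)-c, \tag{2.3}$$
where $c$ is chosen so that $V(0)=0$. The measure $\sigma$ has mass $D$. The function $V$ is even and continuous on $\mathbb C$, is harmonic off $[-a,a]$, and equals $D\log|z|+O(1)$ at infinity.

**Lemma 2.1.** *For real $x$ we have $V(x)\le Qx^2$, with equality on $[-a,a]$. Moreover,*
$$V(x)\le(1-s)Qx^2+D\tau, \tag{2.4}$$
*with equality at $x=a\cosh\tau$.*

*Proof.* The Stieltjes transform of the semicircle law is
$$\int\frac{d\sigma(y)}{z-y}=2Q\big(z-\sqrt{z^2-a^2}\big).$$
Hence $V'(x)=2Qx$ on $(-a,a)$, and $V'(x)=2Q(x-\sqrt{x^2-a^2})$ for $x>a$. This proves the first assertion. It also gives
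$$V(a\cosh r)=D(\cosh^2r-\cosh r\sinh r+r),\qquad r\ge0 .$$
On $(0,\infty)$, the derivative of $V(x)-(1-s)Qx^2$ changes sign once, from positive to negative. It does so where $\sqrt{x^2-a^2}=sx$, that is, at $x=a\cosh\tau$. The value there is $D\tau$. ∎

We allow the constant $-\infty$ as a subharmonic function.

**Proposition 2.2.** *Let $D>0$ and $Q\ge0$. Suppose that $U$ is subharmonic on $\mathbb C$, that $U(z)-D\log(1+|z|)$ is bounded above, and that $U(t)\le Qt^2$ for $t\in[-1,1]$. Then*
$$U(1)\le(1-s)Q+D\tau .$$

*Proof.* If $Q\le D$, then $U(1)\le Q\le(1-s)Q+Ds$, and $s\le\tau$.

If $Q>D$, then $a<1$. The function $U-V$ is subharmonic and bounded above on $\mathbb C\setminus[-a,a]$. By upper semicontinuity and Lemma 2.1, its upper limit at each point of $[-a,a]$ is nonpositive. The singularity at infinity is removable, so the maximum principle gives $U\le V$; see [Ran, Section 3.6]. Now apply (2.4) at $x=1$. ∎

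In the rest of this section we embed $E$ isometrically in a complex space $\ell^\infty(I)$ and extend $P$ to $\mathbb C^n$. The logarithm of the norm of a holomorphic function is subharmonic. By Fatou's lemma and Fubini's theorem, so is the expectation of a random subharmonic function which has, locally, an integrable upper bound. Below, such a bound is supplied by
$$|P(w)|_E\le C_P(1+|w|)^d,\qquad w\in\mathbb C^n . \tag{2.5}$$

### 2.2. Log-concave measures

*Proof of Theorem 1.1 (1).* After restricting to the affine hull of the support, we may assume that $\mu$ has a density. Let $\nu$ be as in (2.2) and put $H=H(\nu|\mu)$. Let $X\sim\nu$ and $Y\sim\mu$ be optimally coupled for the quadratic cost.

Relative entropy with respect to a log-concave measure is displacement convex ([Mc], [AGS, Section 9.4]). Since $H(\mu|\mu)=0$, the law $\nu_\lambda$ of $Y+\lambda(X-Y)$ therefore satisfies
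$$H(\nu_\lambda|\mu)\le\lambda H,\qquad0\le\lambda\le1 .$$
Define
$$U(z)=\mathbb E\log\big|P\big(Y+z^2(X-Y)\big)\big|_E,\qquad z\in\mathbb C .$$
This function is subharmonic, and $U(z)\le2d\log(1+|z|)+O(1)$ by (2.5). Applying (2.1) to $\nu_{t^2}$ gives $U(t)\le t^2H/p$ on $[-1,1]$. Proposition 2.2, with $D=2d$ and $Q=H/p$, yields
$$\int\log|P|_E\,d\nu=U(1)\le\frac Hq+2d\tau .$$
This is (2.2) with $\kappa=1$. ∎

### 2.3. The Gaussian measure

*Proof of Theorem 1.1 (2).* Let $\nu$ be as in (2.2) and put $H=H(\nu|\gamma_n)$. This time take $X\sim\nu$ and $Y\sim\gamma_n$ independent. The Gaussian logarithmic Sobolev inequality gives exponential decay of entropy along the Ornstein–Uhlenbeck semigroup [BGL, Chapter 5]. Thus the law $\nu_t$ of $tX+\sqrt{1-t^2}\,Y$ satisfies
$$H(\nu_t|\gamma_n)\le t^2H,\qquad-1\le t\le1, \tag{2.6}$$
where negative $t$ is covered by reflection in the origin.

The function
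$$W(\theta)=\mathbb E\log|P(X\cos\theta+Y\sin\theta)|_E,\qquad\theta\in\mathbb C,$$
is subharmonic and $2\pi$-periodic. It is even because $Y$ is symmetric and independent of $X$. Hence $W(\theta)=U(\cos\theta)$ for a function $U$ on $\mathbb C$.

The cosine has local inverses away from $\pm1$, so $U$ is subharmonic there. A subharmonic function equals its punctured upper limit at every point. Applying this to $W$ at $0$ and $\pi$, we find that $U(\pm1)$ is the punctured upper limit of $U$ at $\pm1$. By the removable singularity theorem, $U$ is subharmonic on $\mathbb C$.

Since $|\sin\theta|\le1+|\cos\theta|$, (2.5) gives $U(z)\le d\log(1+|z|)+O(1)$. By (2.1) and (2.6), $U(t)\le t^2H/p$ on $[-1,1]$. Proposition 2.2, with $D=d$ and $Q=H/p$, gives (2.2) with $\kappa=2$. ∎

## 3. The discrete cube

On the cube, our path will be defined only at equally spaced times. We first show that Proposition 2.2 survives on a sufficiently fine grid, at the cost of a polynomial factor. This factor will disappear when we take tensor powers.

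### 3.1. Polynomials on a grid

For an integer $b\ge1$, let $\Gamma_b=\{1-2j/b: j=0,1,\dots,b\}$.

**Proposition 3.1.** *Let $0\le Q\le b\log2$. If a real polynomial $R$ of degree at most $k$ satisfies $|R(t)|\le e^{Qt^2}$ on $\Gamma_b$, then*
$$|R(1)|\le e^2b^5\exp\big((1-s)Q+(k+1)\tau\big).$$

*Proof.* Put $D=k+1$. If $Q\le D$, the bound $|R(1)|\le e^Q$ suffices, as in Proposition 2.2.

Suppose that $Q>D$, and take $a<1$, $\sigma$ and $V$ from (2.3). Since $4\log2<\pi$, the density of $\sigma$ is at most $2Q/\pi<b/2$. Divide $[-a,a]$ into intervals $I_1,\dots,I_D$ of $\sigma$-mass one, ordered from left to right. Each is longer than $2/b$. Hence $D\le b$, and we can choose $t_i\in\Gamma_b$ in the interior of $I_i$. Lagrange interpolation gives
$$R(1)=\sum_{l=1}^DR(t_l)\prod_{i\ne l}\frac{1-t_i}{t_l-t_i}. \tag{3.1}$$
Set $g(x,y)=\log(|x-y|/2)$, which is nonpositive on $[-1,1]^2$. The function $G(x)=\int g(x,y)\,d\sigma(y)$ differs from $V$ by a constant.

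We first estimate the denominator in (3.1). For $i\ge l+2$, monotonicity gives $g(t_l,t_i)\ge\int_{I_{i-1}}g(t_l,y)\,d\sigma(y)$. For $i\le l-2$, the same holds with $I_{i+1}$. These intervals are distinct, and each of the at most two remaining terms is at least $-\log b$. Since $g\le0$,
$$\sum_{i\ne l}g(t_l,t_i)\ge G(t_l)-2\log b .$$

For the numerator we use $g(1,t_1)\le0$, and $g(1,t_i)\le\int_{I_{i-1}}g(1,y)\,d\sigma(y)$ for $i\ge2$. When we sum over $i\ne l$, at most two intervals are omitted. By the bound on the density, each of them satisfies
$$\int_Ig(1,y)\,d\sigma(y)\ge\frac b2\int_0^{2/b}\log\frac u2\,du=-1-\log b .$$
Therefore
$$\sum_{i\ne l}g(1,t_i)\le G(1)+2+2\log b .$$

Finally, $|R(t_l)|\le e^{Qt_l^2}=e^{V(t_l)}$ by Lemma 2.1. Each term of (3.1) thus has absolute value at most $e^2b^4e^{V(1)}$. There are at most $b$ terms, and (2.4) completes the proof. ∎

### 3.2. Proof of Theorem 1.1 (3)

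The relative entropy of a random sign with mean $m$ is
$$h(m)=\frac{1+m}2\log(1+m)+\frac{1-m}2\log(1-m)=\sum_{r\ge1}\frac{m^{2r}}{2r(2r-1)} .$$
The series shows that
$$h(tm)\le t^2h(m),\qquad h(m)\le m\log2\qquad(|t|\le1,\ 0\le m\le1). \tag{3.2}$$
We also use the standard estimate [CT, Chapter 11]
$$2^{M}\binom Mi^{-1}\le(M+1)\exp\Big(M\,h\Big(\frac{2i}M-1\Big)\Big),\qquad0\le i\le M. \tag{3.3}$$

By continuity, it suffices to prove (2.2) when $\nu$ has rational weights and is supported in $\{P\ne0\}$. Fix such a $\nu$, and let $N$ tend to infinity through the common multiples of the denominators. Below, $N^{O(1)}$ denotes a factor bounded by a power of $N$, with exponent depending only on $n,p,q$.

**Step 1: matrices of type $\nu$.** Let $\mathcal X$ be the set of $N\times n$ sign matrices in which each $x\in\{-1,1\}^n$ occurs as a row exactly $N\nu(x)$ times. A *prefix* is a word $v\in\{-1,1\}^\ell$, with $0\le\ell\le n-1$, that begins some point of the support of $\nu$. There are fewer than $2^n$ prefixes.

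For $X\in\mathcal X$ and a prefix $v$ of length $\ell$, let $B_v(X)$ be the set of positions in column $\ell+1$ whose row begins with $v$. These blocks partition the $Nn$ positions. The block $B_v(X)$ is determined by the first $\ell$ columns of $X$.

The following data do not depend on $X\in\mathcal X$:

- the size $N_v$ of $B_v(X)$;
- the majority sign $\epsilon_v$ in this block, with ties resolved as $+1$;
- the number $k_v\ge N_v/2$ of entries of the block equal to $\epsilon_v$.

Put
$$b_v=2k_v-N_v,\qquad m_v=\frac{b_v}{N_v},\qquad Q_v=\frac{N_vh(m_v)}p .$$
Building $X$ one column at a time, and using the chain rule for entropy, we get
$$|\mathcal X|=\prod_v\binom{N_v}{k_v},\qquad\sum_vQ_v=\frac NpH(\nu|\mu). \tag{3.4}$$
Moreover, $Q_v\le b_v\log2$ by (3.2) and $p\ge1$.

**Step 2: a discrete path.** Fix integers $0\le j_v\le b_v$, one for each prefix. Choose $X$ uniformly from $\mathcal X$. Independently in each block $B_v(X)$, choose a uniformly random set of $j_v$ of the $k_v$ entries equal to $\epsilon_v$, and reverse their signs. Call the resulting matrix $Z$. We claim that every sign matrix $z$ satisfies
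$$\mathbb P(Z=z)\le\prod_v\binom{N_v}{k_v-j_v}^{-1}. \tag{3.5}$$

Indeed, there are $\prod_v\binom{N_v}{k_v}\binom{k_v}{j_v}$ possible pairs $(X,Z)$, all equally likely. Given $Z=z$, reconstruct $X$ one column at a time. Once the earlier columns of $X$ are known, so are the blocks in the next column. In the block indexed by $v$, the matrix $z$ must have exactly $N_v-k_v+j_v$ entries equal to $-\epsilon_v$; otherwise there is no continuation. We must specify which $j_v$ of these entries were reversed. So there are at most $\prod_v\binom{N_v-k_v+j_v}{j_v}$ choices of $X$. The identity
$$\binom{N_v}{k_v}\binom{k_v}{j_v}=\binom{N_v}{k_v-j_v}\binom{N_v-k_v+j_v}{j_v}$$
now gives (3.5).

Let $\mathcal V=\{v:b_v\ge1\}$. For $v\in\mathcal V$ set $t_v=1-2j_v/b_v$, so that $2(k_v-j_v)/N_v-1=t_vm_v$. For the other prefixes, $j_v=m_v=Q_v=0$. Thus the choices of $(j_v)$ correspond to the points $t$ of the grid $\Gamma=\prod_{v\in\mathcal V}\Gamma_{b_v}$. By (3.2), (3.3) and (3.5),
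$$2^{Nn}\,\mathbb P(Z=z)\le N^{O(1)}\exp\Big(p\sum_{v\in\mathcal V}Q_vt_v^2\Big). \tag{3.6}$$

**Step 3: a scalar polynomial on the grid.** For each $x\in\{-1,1\}^n$, choose a real linear functional $\varphi_x$ on $E$ of norm at most one, with $\varphi_x(P(x))=|P(x)|_E$. Denote the rows of $X$ and $Z$ by $X^i$ and $Z^i$, and define
$$R(t)=\mathbb E\prod_{i=1}^N\varphi_{X^i}\big(P(Z^i)\big),\qquad t\in\Gamma .$$
At $t=\mathbf 1=(1,\dots,1)$ we have $Z=X$, and hence
$$R(\mathbf 1)=\exp\Big(N\int\log|P|_E\,d\nu\Big). \tag{3.7}$$
Since $p\ge1$ and $\|P\|_p=1$, Jensen's inequality and (3.6) give
$$|R(t)|\le\Big(\mathbb E\prod_{i=1}^N|P(Z^i)|_E^p\Big)^{1/p}\le N^{O(1)}\exp\Big(\sum_{v\in\mathcal V}Q_vt_v^2\Big). \tag{3.8}$$

We claim that $R$ agrees on $\Gamma$ with a polynomial of total degree at most $Nd$. For fixed $X$, the product defining $R$ has degree at most $Nd$ in the entries of $Z$. It is therefore a linear combination of indicators of the events "all positions in $T$ are reversed", with $|T|\le Nd$ and with coefficients independent of $t$.

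Given $X$, such an event has probability zero if $T$ contains a position that does not carry the majority sign of its block. Otherwise, with $r_v=|T\cap B_v(X)|$, its probability is
$$\prod_v\frac{j_v(j_v-1)\cdots(j_v-r_v+1)}{k_v(k_v-1)\cdots(k_v-r_v+1)} .$$
This is a polynomial in $t$ of degree at most $|T|$. Averaging over $X$ proves the claim.

**Step 4: distributing the degree among the blocks.** For $v\in\mathcal V$, let $\pi_{v,0},\dots,\pi_{v,b_v}$ be the orthonormal polynomials, with $\deg\pi_{v,k}=k$, for the inner product
$$\langle f_1,f_2\rangle_v=\sum_{u\in\Gamma_{b_v}}f_1(u)f_2(u)e^{-2Q_vu^2}.$$
Their normalization implies $|\pi_{v,k}(u)|\le e^{Q_vu^2}$ on $\Gamma_{b_v}$. By Proposition 3.1,
$$|\pi_{v,k}(1)|\le N^{O(1)}\exp\big((1-s)Q_v+k\tau\big). \tag{3.9}$$

On $\Gamma_{b_v}$, the monomial $u^r$ lies in the span of the $\pi_{v,k}$ with $k\le\min\{r,b_v\}$. Step 3 therefore gives an expansion
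$$R(t)=\sum_{|\alpha|\le Nd}c_\alpha\prod_{v\in\mathcal V}\pi_{v,\alpha_v}(t_v),\qquad t\in\Gamma,$$
where $0\le\alpha_v\le b_v$ and $|\alpha|=\sum_v\alpha_v$. The number of terms is at most $|\Gamma|\le(N+1)^{2^n}$. Parseval's identity and (3.8) show that $\sum_\alpha c_\alpha^2\le N^{O(1)}$, and hence $\sum_\alpha|c_\alpha|\le N^{O(1)}$. Using (3.9) and (3.4), we obtain
$$R(\mathbf 1)\le N^{O(1)}\exp\Big((1-s)\sum_vQ_v+Nd\tau\Big)=N^{O(1)}\exp\Big(\frac NqH(\nu|\mu)+Nd\tau\Big).$$
Compare this with (3.7), take logarithms, divide by $N$, and let $N\to\infty$. The result is (2.2) with $\kappa=2$. ∎

## 4. Some applications of Theorem 1.1

### 4.1. Entropy inequalities

*Proof of Corollary 1.3.* We may assume that $\|P\|_p>0$. Differentiation gives
$$\frac{\partial}{\partial q}\log\|P\|_q=\frac{\mathrm{Ent}_\mu(|P|_E^q)}{q^2\int|P|_E^q\,d\mu}. \tag{4.1}$$
The two sides of (1.3) agree at $q=p$. Comparing their logarithmic derivatives there gives (1.4).

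Suppose that (1.4) held with some $\beta<2/\kappa$ in place of $2/\kappa$ on an interval of exponents. Integrating (4.1) would give $K_d\le(q/p)^{\beta d}$ for $p<q$ in that interval. For $q$ close to $p$, this contradicts Theorem 1.2. ∎

### 4.2. The Gaussian Carbery–Wright inequality

*Proof of Corollary 1.4.* If $pd\ge1$, then (1.5) follows from (1.3). If $qd\le1$, it follows from (1.2). In the remaining case, use (1.2) between the exponents $p$ and $1/d$, and (1.3) between $1/d$ and $q$.

By [CW, Theorem 8], every log-concave probability measure and every real polynomial of degree at most $d$ with $\|P\|_{1/d}>0$ satisfy
$$\mu(|P|\le\alpha)\le C\big(\alpha/\|P\|_{1/d}\big)^{1/d},\qquad\alpha>0 .$$
Take $\mu=\gamma_n$ and $\alpha=\varepsilon\|P\|_2$. Theorem 1.1 (2) gives
$$\big(\|P\|_2/\|P\|_{1/d}\big)^{1/d}\le\sqrt{4d-1},$$
which proves (1.6).

For $P(x)=x_1^d$, the quantity $\|P\|_2^{1/d}$ is of order $\sqrt d$. The probability in (1.6) is then of order $\sqrt d\,\varepsilon^{1/d}$ for small $\varepsilon$. ∎

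### 4.3. Small sets and deviation from the mean

*Proof of Corollary 1.5.* Choose $q$ so that $s=D^{-1/3}/2$. Since $s\le1/2$, we have $\tau\le s+\frac49s^3$. Hölder's inequality and (1.3) give
$$\int_A|P|_E^p\,d\mu\le\mu(A)^s\|P\|_q^p\le\mu(A)^se^{D\tau}\|P\|_p^p\le e^{-1+1/18}\|P\|_p^p .$$
This proves (1.7). The set $\{P>\int P\,d\mu\}$ carries exactly half of the $L^1$ norm of $P-\int P\,d\mu$. So (1.8) follows from (1.7) with $p=1$.

For optimality, let $L_k$ be the $k$th orthogonal polynomial of either $\gamma_1$ or the standard exponential measure, and let $x_k$ be its largest zero. The polynomial $L_k(x)^2/(x-x_k)$ has degree $d=2k-1$. It has mean zero by orthogonality, and it is positive exactly on $(x_k,\infty)$.

The classical asymptotics are $x_k\sim2\sqrt k$ and $x_k\sim4k$, respectively [Sz, Chapter VI]. Hence this half-line has measure $e^{-(1+o(1))d}$ in the Gaussian case and $e^{-(2+o(1))d}$ in the exponential case. The Gaussian example passes to the cube by the central limit theorem and convergence of moments. ∎

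*Remark.* Every set $B\subset\{-1,1\}^n$ of measure at least $1-\exp(-d-2d^{1/3})$ supports a distribution whose coordinates are unbiased and $d$-wise independent. Otherwise, separation of convex sets would give a polynomial of degree at most $d$ and mean zero which is negative on $B$, contrary to (1.8). The examples above show that the base $e$ is optimal. This duality was used by Austrin and Håstad [AH].

## Appendix

Here we show that the bases in Theorem 1.1 cannot be lowered. The examples are polynomials in one variable whose zeros follow the semicircle law.

*Proof of Theorem 1.2.* The upper bound is Theorem 1.1. Since $K_d$ is nondecreasing, it suffices to prove the lower bound along even $d$.

Take $D=Q=1$ in (2.3). Choose $y_1,\dots,y_d\in[-1,1]$ in pairs $\pm y$, so that their empirical measures converge weakly to $\sigma$ as $d\to\infty$. Set
$$P_d(x)=e^{-cd}\prod_{i=1}^d(x-y_i).$$
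Then $d^{-1}\log|P_d|\to V$ locally uniformly on $(1,\infty)$. We also have
$$d^{-1}\log|P_d|\le V+o(1) \tag{A.1}$$
uniformly on compact subsets of $\mathbb R$. To see this, bound $\log|x-y|$ above by the continuous kernel $\log\max\{|x-y|,\eta\}$. Let $d\to\infty$ and then $\eta\to0$, using that $\sigma$ has bounded density. Finally, for $|x|$ larger than a fixed constant,
$$d^{-1}\log|P_d(x)|\le\log(1+|x|)-c\le x^2-|x| . \tag{A.2}$$

For $j\in\{0,1\}$, consider the probability measure on $\mathbb R$ with density proportional to $|x|^je^{-pdx^2}$. Its normalizing constant is $e^{o(d)}$. Since $V(x)\le x^2$, (A.1) and (A.2) give $\|P_d\|_p\le e^{o(d)}$. Integrating over small neighborhoods of $x_*=\cosh\tau>1$ and using Lemma 2.1, we also get
$$\liminf_{d\to\infty}\frac1d\log\|P_d\|_q\ge V(x_*)-\frac pq\,x_*^2=\tau .$$
Therefore
$$\frac{\|P_d\|_q}{\|P_d\|_p}\ge\Big(\frac{2q}p-1\Big)^{d/2-o(d)} .$$

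For $j=0$ the measure is Gaussian, and rescaling $x$ settles case (2). For $j=1$ the variable $x^2$ is exponentially distributed, and $P_d$ is a polynomial of degree $d/2$ in this variable. This settles case (1).

For case (3), fix $d$ and substitute $(2pdn)^{-1/2}\sum_{i=1}^nx_i$ into $P_d$. As $n\to\infty$, the $L^p$ and $L^q$ norms on the cube converge to the Gaussian ones, by the central limit theorem and the uniform subgaussian bound for these sums. ∎
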